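\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip{\sc Step} #1.}
\newcommand{\proofof}[1]{\bigskip{\sc Proof of #1}.\nopagebreak}

\begin{document}

\title[Unconditional convergence of thresholding]{Unconditional convergence of the thresholding scheme to multi-phase mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the thresholding scheme converges to mean curvature flow without the assumption of energy convergence made by Laux and Otto. The result holds in every dimension, for any number of phases, for any initial partition of finite perimeter, and for all surface tensions obeying the triangle inequality. The limit is a Brakke flow whose densities are sums of surface tensions. It transports the phases, and these satisfy De Giorgi's dissipation inequality. As a consequence, energy convergence itself holds in several situations, among them non-fattening flows of surfaces in three dimensions.
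\end{abstract}
\maketitle

\section{Introduction and context}

The aim of this paper is to remove the hypothesis of energy convergence from the variational theory of the thresholding scheme, for two phases as well as for many.

\smallskip

Thresholding was proposed by Merriman, Bence and Osher \cite{MBO} as an algorithm for mean curvature flow (MCF). For two phases it preserves inclusions, and therefore converges to the viscosity solution \cite{Evans,BG}. Esedo\u{g}lu and Otto \cite{EO} found that it dissipates an approximation $E_h$ of the interfacial area, and extended it to networks with unequal surface tensions.

\smallskip

On this basis, Laux and Otto showed that limits of the scheme are distributional solutions \cite{LO1}, satisfy Brakke's inequality \cite{LO2}, and satisfy De Giorgi's inequality \cite{LO3}. Laux and Lelmi \cite{LL} carried the last result over to many phases and general mobilities. All these theorems \emph{assume} that the time integral of $E_h$ converges to that of the area of the limit. The multi-phase ones also need a conditionally negative definite matrix of surface tensions. The assumption has been verified for mean convex sets \cite{FL}, and an analogue holds for a time-continuous median filter \cite{KL}.

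\smallskip

For other approximations of MCF there are unconditional results, in which the lost area is retained in a varifold solution in the sense of Brakke \cite{Brakke}. For the scalar Allen--Cahn equation these are due to Ilmanen \cite{Il93}, Tonegawa \cite{Ton}, and Hensel and Laux \cite{HL}. For networks with equal tensions, Kim, Stuvard and Tonegawa \cite{KT,ST} use a modification of Brakke's construction. Two recent papers are closest to ours. Laux and Takasao \cite{LT} obtain a rectifiable Brakke flow from a specially designed Allen--Cahn system with equal tensions. De Gennaro and Stuvard \cite{DS} obtain an integral Brakke flow that transports the phase from the two-phase Almgren--Taylor--Wang scheme, in dimensions up to seven.

\smallskip

Theorem \ref{Th} is a result of this kind for thresholding. To our knowledge it is the first, even for two phases. The only condition on the surface tensions is the triangle inequality, without which the interfacial energy is not lower semi-continuous.

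\smallskip

The proof rests on three observations. First, the energy of a \emph{pair} of consecutive iterates decreases for all surface tensions; such Lyapunov functions are classical for threshold automata \cite{GFP}. We compare the next iterate with the previous one transported by a vector field, and optimize over the field in the limit. This device is used for the Almgren--Taylor--Wang scheme in \cite{DS}. Here it takes the place of De Giorgi's variational interpolation.

\smallskip

Second, the Gaussian isoperimetric inequality shows that the distance to the interface, followed backward along a Gaussian random walk, is dominated by a reflected one-dimensional walk. This gives a lower density bound without any monotonicity formula. Third, the triangle inequality makes the stress tensor non-negative, and it can only degenerate for the profile of a flat interface. This sharpens the subadditivity argument of \cite{EO}, and replaces the bound on the discrepancy in \cite{Il93,LT}.

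\smallskip

We do not prove that the energies always converge. Theorem \ref{Th} shows that this is equivalent to the absence of higher multiplicity in the limiting Brakke flow, which we establish only in the cases of Corollary \ref{Co}. Also, as in \cite{LO1,LO2}, our mobilities are the inverses of the surface tensions; the independent mobilities of \cite{LL} are not covered.

\section{Main result and structure of proof}

We work on the torus $\T=\R^d/\mathbb{Z}^d$, $d\ge2$. Integrals in $x$ are over $\T$, while integrals in $z$ and convolutions are over $\R^d$. The surface tensions are given by a metric $\sigma$ on the set of phases $\{1,\dots,P\}$, and $\underline\sigma:=\min_{i\ne j}\sigma(i,j)$. Constants $0<c,C<\infty$ depend only on $d$ and $\sigma$ unless stated otherwise.

A partition is a Borel map $w\colon\T\to\{1,\dots,P\}$, and $\chi_i$ is the characteristic function of $\{w=i\}$. If all $\chi_i$ are in $BV$, the interfacial energy is the measure
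\[
|\nabla w|_\sigma:=\sum_{i<j}\sigma(i,j)\,\HH^{d-1}\llcorner\big(\partial^*\{w=i\}\cap\partial^*\{w=j\}\big).
\]
At $\HH^{d-1}$-a.~e.\ point, the blow-ups of $w$ then converge to a partition taking values $w^+$ and $w^-$ on the two sides of a hyperplane, with $w^+=w^-$ off the interfaces \cite[Section 4.4]{AFP}.

\medskip

Let $G_h(z):=(2\pi h)^{-d/2}\exp(-\frac{|z|^2}{2h})$. Given $w^0$, the scheme of \cite{EO} is
\begin{align}\label{scheme}
w^n(x)\in\mathop{\rm argmin}_i\psi^n_i(x),\qquad\psi^n_i:=G_h*\sigma(i,w^{n-1}),
\end{align}
where ties are broken in any measurable way. The associated energy is
\[
E_h(w):=\frac{1}{2\sqrt h}\iint G_h(z)\,\sigma(w(x),w(x-z))\,dz\,dx.
\]
For $P=2$ and $\sigma(1,2)=1$ these are the scheme and the energy of \cite{LO3}.

With $c_0:=\frac1{\sqrt{2\pi}}$, the measure $\gamma(dz):=\frac{1}{2c_0}G_1(z)dz$ satisfies, for unit vectors $\nu$,
\begin{align}\label{moments}
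\int|z\cdot\nu|\,\gamma(dz)=1,\qquad\int z\otimes z\,|z\cdot\nu|\,\gamma(dz)=I+\nu\otimes\nu.
\end{align}
Setting $w^{-1}:=w^0$, we measure the energy of two consecutive iterates by
\begin{align*}
m^n(x,z)&:=\frac1{\sqrt h}\,\sigma\big(w^n(x),w^{n-1}(x-\sqrt hz)\big),\\
\rho^n(x)&:=\int m^n(x,z)\,\gamma(dz).
\end{align*}
For $t\in[nh,(n+1)h)$ we write $w_h(t)$, $m_h(t)$, $\rho_h(t)$ for $w^n$, $m^n$, $\rho^n$.

\begin{theorem}\label{Th}
Let $w^0$ be a partition with $E_0:=\int|\nabla w^0|_\sigma<\infty$. Every sequence $h\downarrow0$ has a subsequence such that
\[
w_h(t)\to w(t)\ \text{a.~e.}\quad\text{and}\quad\rho_h(t)dx\rightharpoonup\mu_t\qquad\text{for all }t>0.
\]
With $w(0):=w^0$ and $\mu_0:=|\nabla w^0|_\sigma$, every such limit has the following properties.

i) For all $s,t\ge0$ we have $|\{w(t)\neq w(s)\}|\le CE_0\sqrt{|t-s|}$ and $|\nabla w(t)|_\sigma\le\mu_t$. Moreover,
\begin{align}\label{energy}
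E_h(w_h(t))\to c_0\,\mu_t(\T)\quad\text{in }L^1_{loc}([0,\infty)).
\end{align}

ii) For a.~e.\ $t$, $\mu_t=\theta\,\HH^{d-1}\llcorner\Gamma_t$ with a countably $(d-1)$-rectifiable set $\Gamma_t$, whose unit normal we call $\nu$. At $\mu_t$-a.~e.\ point there are phases $i_0,\dots,i_L$ with
\begin{align}\label{chain}
\theta=\sum_{l=1}^L\sigma(i_{l-1},i_l),\qquad i_0=w^-,\quad i_L=w^+.
\end{align}

iii) There is a vector field $H\in L^2(\mu_tdt)$, parallel to $\nu$, such that for a.~e.\ $t$ and all smooth $\xi$
\begin{align}\label{curv}
\int(I-\nu\otimes\nu):\nabla\xi\,d\mu_t=-\int H\cdot\xi\,d\mu_t.
\end{align}
For all $0\le t_1<t_2$ and all smooth $\zeta\ge0$,
\begin{align}\label{brakke}
\int\zeta\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(\partial_t\zeta+\frac12H\cdot\nabla\zeta-\frac12\zeta|H|^2\Big)d\mu_tdt.
\end{align}

iv) Let $\nu_i$ be the inner normal of phase $i$ and $V_i:=-\frac12H\cdot\nu_i$. Then for all $\zeta\in C_0^\infty([0,\infty)\times\T)$
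\begin{align}\label{transport}
\int\zeta(0)\chi_i^0\,dx+\iint\partial_t\zeta\,\chi_i\,dxdt+\iint\zeta V_i\,|\nabla\chi_i|dt=0.
\end{align}
Writing $V^2$ for the common value of $V_i^2$ and $V_j^2$ on the interface between $i$ and $j$, we have for every $T>0$
\begin{align}\label{degiorgi}
\int|\nabla w(T)|_\sigma+\int_0^T\!\!\int\Big(V^2+\big|\frac H2\big|^2\Big)|\nabla w|_\sigma dt\le\int|\nabla w^0|_\sigma.
\end{align}
\end{theorem}

The factor $\frac12$ in the velocity comes from the normalization of $G_h$. For equal tensions, $\mu_t$ is an integral Brakke flow, and $(w,\mu)$ is a generalized $BV$ flow in the sense of \cite{ST}. For two phases, (\ref{chain}) says that the multiplicity is odd on the phase boundary and even elsewhere.

The hypothesis of \cite{LO3} is
\begin{align}\label{hyp}
\limsup_{h\downarrow0}\int_0^TE_h(w_h(t))dt\le c_0\int_0^T\!\!\int|\nabla w|_\sigma dt.
\end{align}
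By i), it holds if and only if $\mu_t=|\nabla w(t)|_\sigma$ for a.~e.\ $t<T$. Thus Theorem \ref{Th} contains \cite[Theorem 1]{LO3}. It shows that the transport equation and De Giorgi's inequality stated there hold without (\ref{hyp}), once $H$ is understood as the curvature of $\mu_t$.

\begin{corollary}\label{Co}
Every limit in Theorem \ref{Th} satisfies (\ref{hyp}) in each of the following cases.

a) $\sqrt{2\pi t}\,G_t*\mu_0<2\underline\sigma$ on $\T$ for all $t\in(0,T)$.

b) $P=2$, $T$ is arbitrary, and the initial interface is a smooth hypersurface whose level set flow is a smooth flow outside a closed set $\mathcal S\subset(0,\infty)\times\T$ of vanishing $(d-1)$-dimensional parabolic Hausdorff measure.
\end{corollary}

Case a) is the analogue of criteria in \cite{ST,DS}. For equal tensions and small $T$, it covers planar networks of $C^1$ curves meeting in threes at $120^\circ$.

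As for b), Bamler and Kleiner \cite[Theorems 1.1 and 1.9]{BK} prove the following: if the level set flow of a smooth compact surface in $\R^3$ does not fatten, it is smooth outside a set of parabolic dimension at most one. Hence for every such surface in the open unit cube, \cite[Theorem 1]{LO3} holds as stated, for all times and without (\ref{hyp}). By \cite[Corollaries 1.3 and 1.4]{BK}, this includes all embedded spheres and generic surfaces.

\medskip

The first lemma collects the variational information on the scheme. Part ii) is a dual form of Brakke's inequality. It is linear in $m^n$, so that weak convergence will suffice.

\begin{lemma}\label{Le1}
i) We have $\rho^1\le\rho^0$ and $\int\rho^{n+1}dx\le\int\rho^ndx\le E_0$. For continuous $\zeta\ge0$, $\limsup_{h\downarrow0}\int\zeta\rho^0dx\le\int\zeta|\nabla w^0|_\sigma$. With $\tilde x:=x-\sqrt h(a+b)$,
\begin{align}\label{tri}
m^n(x,a+b+c)\le m^n(x,a)+m^n(\tilde x,-b)+m^n(\tilde x,c).
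\end{align}
For every $z$ and every continuous $\zeta\ge0$, with $r:=C\sqrt h(1+|z|)$,
\begin{align}\label{growth}
\int\zeta\,m^n(x,z)dx\le C(1+|z|)\int\big(\sup_{B_r(x)}\zeta\big)\rho^ndx.
\end{align}

ii) For $n\ge1$, smooth $\zeta\ge0$, a smooth vector field $\xi$, and small $h$,
\begin{multline}\label{dual}
\frac1h\int\zeta(\rho^{n+1}-\rho^n)dx\le\iint\Big((2I-z\otimes z):\nabla\big(\zeta\xi-\tfrac12\nabla\zeta\big)\\
+\frac\zeta2\big((z\cdot\xi)^2-|\xi|^2\big)\Big)m^n\,dx\,\gamma(dz)+O(\sqrt h),
\end{multline}
where the error is controlled by $E_0$ and the $C^3$ norms of $\zeta$ and $\xi$.

iii) For $n\ge1$ and $h\le c$, the stress tensor
\begin{multline}\label{stress}
S^n:=G_h*\int\Big(\big(m^n(\cdot,z)+m^n(\cdot+\sqrt hz,z)\big)I\\
-\int_0^1m^n(\cdot+s\sqrt hz,z)ds\;z\otimes z\Big)\gamma(dz)
\end{multline}
satisfies
\begin{align}\label{divS}
\int|\nabla\cdot S^n|dx\le\Delta^n+CE_0,\qquad\Delta^n:=\frac1h\int(\rho^n-\rho^{n+1})dx.
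\end{align}
\end{lemma}

The second lemma is a clearing-out statement: wherever there is an interface, there was a definite amount of energy at all earlier times. Fix $R=R(d)$ with $\int_{B_R}G_1>\frac12$, and read $G_0*$ as the identity.

\begin{lemma}\label{Le2}
If $G_h*\chi_i^{n-1}(x)>\frac12$, then $w^n(x)=i$. Furthermore, there are closed sets $\Sigma^n\subset\T$, $n\ge1$, with two properties.

i) If $x\notin\Sigma^n$, then $w^n$ is constant on $B_{R\sqrt h}(x)$ and $w^{n+1}(x)=w^n(x)$.

ii) If $x\in\Sigma^n$ and $0\le j<n$, then $\sqrt{(j+1)h}\;G_{jh}*\rho^{n-j}(x)\ge c$.
\end{lemma}

The third lemma concerns the limiting form of (\ref{tri}). We need three terms rather than two because $m^n$ involves two different iterates.

\begin{lemma}\label{Le3}
Let $D\colon\R^d\to[0,\infty)$ be measurable with at most linear growth, and suppose that
\begin{align}\label{sub}
D(a+b+c)\le D(a)+D(-b)+D(c)\quad\text{for a.~e.\ }(a,b,c).
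\end{align}
Then $\int(2-(z\cdot\nu)^2)D(z)\gamma(dz)\ge0$ for every unit vector $\nu$. Equality holds only if $D$ agrees a.~e.\ with a multiple of $|z\cdot\nu|$.
\end{lemma}

The two propositions describe the limit at a fixed time. The first derives the convergence that \cite[Lemma 3]{LO3} obtains from (\ref{hyp}). The second identifies the density.

\begin{proposition}\label{Pr1}
Consider a sequence $h\downarrow0$ and indices $n=n(h)\ge1$ such that $\Delta^n$ stays bounded, $w^n\to w$ a.~e., and $\rho^ndx\rightharpoonup\mu$. Suppose that $\mu$ is concentrated on a set of finite $\HH^{d-1}$-measure. Then $\mu=\theta\,\HH^{d-1}\llcorner\Gamma$ is rectifiable, and with $\nu$ the normal of $\Gamma$,
\begin{align}\label{flat}
m^n\,dx\,\gamma(dz)\rightharpoonup|z\cdot\nu|\,\mu(dx)\gamma(dz),
\end{align}
also against continuous functions of polynomial growth in $z$. Moreover, $E_h(w^n)\to c_0\mu(\T)$ and $|\nabla w|_\sigma\le\mu$.
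\end{proposition}

\begin{proposition}\label{Pr2}
In the situation of Proposition \ref{Pr1}, (\ref{chain}) holds $\mu$-almost everywhere.
\end{proposition}

\section{Proofs}

{\sc Proof of Theorem \ref{Th}}.\nopagebreak

\step{1} Convergence of the energy measures. Let $\zeta\ge0$ be smooth. By (\ref{dual}) with $\xi=0$, (\ref{growth}), and $\rho^1\le\rho^0$, the sequence $\int\zeta\rho^ndx-C_\zeta nh$ is non-increasing in $n$, for some $C_\zeta$ independent of $h$. Helly's theorem and a diagonal argument in $\zeta$ give a subsequence with $\rho_h(t)dx\rightharpoonup\mu_t$ for all $t>0$. Clearly $\mu_t(\T)\le E_0$.

\step{2} Convergence of the partitions. Along a further subsequence, the sets $\{(nh,x):n\ge1,\ x\in\Sigma^n\}$ converge in the sense of Kuratowski to a closed set $\Sigma\subset[0,\infty)\times\T$, with time slices $\Sigma_t$. Lemma \ref{Le2} ii), applied with $n-j=\lfloor(t-r^2)/h\rfloor$, yields in the limit
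\begin{align}\label{lower}
r\,G_{r^2}*\mu_{t-r^2}(x)\ge c\qquad\text{for }x\in\Sigma_t,\ 0<r^2<t.
\end{align}
Let $r\le1$ and let $x_1,\dots,x_N\in\Sigma_t$ have mutual distance at least $r$. The sum of the periodized kernels $G_{r^2}(x_l-\cdot)$ is at most $Cr^{-d}$, so (\ref{lower}) gives $N\le CE_0r^{1-d}$. Hence
\begin{align}\label{finite}
\HH^{d-1}(\Sigma_t)\le CE_0\qquad\text{for all }t>0.
\end{align}

Every $(t,x)\notin\Sigma$ with $t>0$ lies in an open cylinder that misses the discrete sets for small $h$. By Lemma \ref{Le2} i), $w_h$ is constant on a smaller cylinder. Consequently $\rho_h\to0$ uniformly near $(t,x)$. So $\mu_t$ is concentrated on $\Sigma_t$, and after a diagonal argument $w_h$ converges off $\Sigma$ to a locally constant $w$. By (\ref{finite}), $w_h(t)\to w(t)$ a.~e.\ for every $t>0$.

For the modulus of continuity, suppose $w^n(x)\ne w^k(x)$ with $0\le k<n$. Then $w^{l+1}(x)\neq w^l(x)$ for some $k\le l<n$. We claim that
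\[
\sqrt{(j+1)h}\;G_{jh}*\rho^k(x)\ge c\quad\text{for some }0\le j<n-k.
\]
If $l\ge1$, then $x\in\Sigma^l$, and we use Lemma \ref{Le2} ii) with $j=l-\max\{k,1\}$, together with $\rho^1\le\rho^0$. If $l=0$, the phase $w^0(x)$ has Gaussian mass at most $\frac12$ at $x$, so the claim holds with $j=0$.

Since $G_{jh}\le2^{d/2}G_s$ for $jh\le s\le2jh$, it follows that the characteristic function of $\{w^n\ne w^k\}$ is at most
\[
C\sqrt h\,\rho^k+C\int_0^{2(n-k)h}G_s*\rho^k\,\frac{ds}{\sqrt s}.
\]
Integrating, $|\{w^n\ne w^k\}|\le CE_0\sqrt{(n-k)h}$. This gives the first claim in i).

\step{3} Structure at almost every time. Let $\Delta_h$ be the piecewise constant interpolation of $\Delta^n\ge0$. Then $\int_0^\infty\Delta_hdt\le E_0$, so by Fatou's lemma $\liminf_{h\downarrow0}\Delta_h(t)<\infty$ for a.~e.\ $t$. For such $t>0$, Propositions \ref{Pr1} and \ref{Pr2} apply along a subsequence, thanks to (\ref{finite}). This proves ii) and $|\nabla w(t)|_\sigma\le\mu_t$ for a.~e.\ $t$. The matrix $\nu\otimes\nu$ is determined by the blow-ups of $\mu_t$; in particular it is measurable in $(t,x)$.

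For continuous $g(t,x,z)$ of polynomial growth in $z$, we claim
\begin{align}\label{limit}
\iint g\,m_h(t)\,dx\,\gamma(dz)\to\iint g\,|z\cdot\nu|\,d\mu_t\,\gamma(dz)\quad\text{in }L^1_{loc}(dt).
\end{align}
By (\ref{growth}) both sides are locally bounded, uniformly in $h$. Fix $\Lambda<\infty$. For a.~e.\ $t$, Proposition \ref{Pr1} gives convergence along every subsequence on which $\Delta_h(t)\le\Lambda$. So the difference of the two sides, restricted to $\{\Delta_h\le\Lambda\}$, tends to zero by dominated convergence. The complement of this set has measure at most $E_0/\Lambda$, and (\ref{limit}) follows.

The same argument gives (\ref{energy}). Here $E_h(w^n)\le CE_0$ follows from (\ref{growth}) and (\ref{pm}) below.

\step{4} Brakke's inequality. Let $\zeta\ge0$ and $\xi$ be smooth in $(t,x)$. We apply (\ref{dual}) with $\zeta(nh)$ and $\xi(nh)$, sum over $n$, and pass to the limit using (\ref{limit}) and (\ref{moments}). If $t_1=0$, Lemma \ref{Le1} i) takes care of the first time step and of the initial term. The result is
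\begin{multline}\label{dual2}
\int\zeta\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(\partial_t\zeta+(I-\nu\otimes\nu):\nabla\big(\zeta\xi-\tfrac12\nabla\zeta\big)\\
+\frac\zeta2(\xi\cdot\nu)^2\Big)d\mu_tdt.
\end{multline}
Taking $\zeta=1$ and $t_1=0$, and optimizing over multiples of $\xi$, we find
\[
\Big(\iint(I-\nu\otimes\nu):\nabla\xi\,d\mu_tdt\Big)^2\le2E_0\iint(\xi\cdot\nu)^2d\mu_tdt.
\]
By Riesz' theorem there is $H\in L^2(\mu_tdt)$, parallel to $\nu$, satisfying (\ref{curv}). The integrand in (\ref{dual2}) may now be replaced by
\[
\partial_t\zeta-\zeta H\cdot\xi+\tfrac12H\cdot\nabla\zeta+\tfrac\zeta2(\xi\cdot\nu)^2.
\]
Letting $\xi\to H$ in $L^2(\mu_tdt)$ gives (\ref{brakke}).

Note that $|\nabla w|_\sigma\le\mu$ is equivalent to $|\nabla\sigma(i,w)|\le\mu$ for all $i$, and is thus stable under $L^1$ convergence of $w$ and weak convergence of $\mu$. By (\ref{brakke}), any weak limit of $\mu_s$ as $s\downarrow t$ is dominated by $\mu_t$. Hence $|\nabla w(t)|_\sigma\le\mu_t$ extends to all $t$, which completes i).

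\step{5} The velocity. Write $\mu:=\mu_tdt$. We first show
\begin{align}\label{ac}
|\partial_t\chi_i|\le C|H|\mu\quad\text{on }(0,\infty)\times\T.
\end{align}
Let $0<r^2<s<t$. If $w(s,x)\ne w(t,x)$, then $x\in\Sigma_\tau$ for some $\tau\in[s,t]$. We combine (\ref{lower}) at time $\tau$ with (\ref{brakke}) on $(s-r^2,\tau-r^2)$, taking for $\zeta$ the periodization of $G_{r^2}(x-\cdot)$. This gives
\[
|\chi_i(t)-\chi_i(s)|\le Cr\,G_{r^2}*\mu_{s-r^2}+C\int_{s-r^2}^tr|\nabla G_{r^2}|*(|H|\mu_{t'})\,dt'.
\]
The kernel $r|\nabla G_{r^2}|$ is a fixed multiple of an approximate identity. Testing with a continuous $\varphi(x)\ge0$ and letting $r\downarrow0$ yields
\[
\int\varphi\,|\chi_i(t)-\chi_i(s)|dx\le C\int_s^t\!\!\int\varphi|H|\,d\mu,
\]
which implies (\ref{ac}).

The rest of this step follows an idea of Mugnai and R\"oger \cite{MR}; see also \cite{ST,Tas}. By (\ref{ac}) and i), $\chi_i$ is locally $BV$ in time-space, and its time-space gradient has the form $Ng\mu$ with $|N|=1$ and $g\ge0$. By (\ref{brakke}), the distribution
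\[
\lambda(\zeta):=\int\big(1,\tfrac12H\big)\cdot\nabla_{t,x}\zeta\,d\mu
\]
is non-negative, hence a Radon measure.

Now $g\mu$-a.~e.\ point $y$ has the following properties: it lies in the time-space reduced boundary, it is a Lebesgue point of $g$ and $H$ with respect to $\mu$, $g(y)>0$, and $\lambda(B_r(y))=O(\mu(B_r(y)))$. By De Giorgi's structure theorem, the blow-ups of $\mu$ at $y$, normalized by $r^{-d}$, converge to $g(y)^{-1}\HH^d\llcorner N(y)^\perp$. Choosing $\zeta=r^{1-d}\varphi(\frac{\cdot-y}r)$, we have $\lambda(\zeta)=O(r)$, and so
\[
\int_{N(y)^\perp}\big(1,\tfrac12H(y)\big)\cdot\nabla_{t,x}\varphi\,d\HH^d=0\quad\text{for all }\varphi\in C_0^\infty(\R^{1+d}).
\]
Therefore $(1,\frac12H(y))\cdot N(y)=0$. This means $\partial_t\chi_i=V_i|\nabla\chi_i|dt$, and (\ref{transport}) follows from the continuity of $w$ at $t=0$.

Finally, $V^2+|\frac H2|^2\le\frac12|H|^2$. So (\ref{degiorgi}) follows from (\ref{brakke}) with $\zeta=1$ and from $|\nabla w|_\sigma\le\mu_t$.

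\proofof{Corollary \ref{Co}}

It suffices to show $\theta<2\underline\sigma$ almost everywhere. Indeed, the chain in (\ref{chain}) then has exactly one non-trivial link, so that $\mu_t=|\nabla w(t)|_\sigma$.

\step{1} Case a). We use Huisken's monotonicity formula \cite{Hu}. For $t<t_0$, the function $\zeta=\sqrt{2\pi(t_0-t)}\,G_{t_0-t}(\cdot-x)$ satisfies
\[
\partial_t\zeta+\frac12(I-\nu\otimes\nu):\nabla^2\zeta+\frac{(\nu\cdot\nabla\zeta)^2}{2\zeta}=0
\]
for every unit vector $\nu$. By Cauchy--Schwarz, its periodization satisfies the same relation with $\le$. So (\ref{dual2}) with $\xi=\nabla\zeta/\zeta$ gives
\begin{align}\label{huisken}
\sqrt{2\pi s}\,G_s*\mu_t\le\sqrt{2\pi(s+t)}\,G_{s+t}*\mu_0.
\end{align}
Letting $s\downarrow0$ at a point where $\mu_t$ has a tangent plane, we obtain $\theta\le\sqrt{2\pi t}\,G_t*\mu_0$.

\step{2} Case b). We may assume $\sigma(1,2)=1$. As the initial interface is smooth, (\ref{huisken}) shows that $\theta=1$ for small $t$, and that $\mu_t(B_r)\le Cr^{d-1}$ for $t\le T+1$ and $r\le1$. In this step $C$ may depend on $w^0$ and $T$.

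The support of an integral Brakke flow stays inside the level set flow of its initial support \cite[10.7]{Il94}. We call the latter $\mathcal M_t$, run at speed $\frac12H$. So $\mu_t=\theta\,\HH^{d-1}\llcorner\mathcal M_t$ off $\mathcal S$ for a.~e.\ $t$, where we extend $\theta$ by zero.

Consider a small cylinder around a regular point. By (\ref{curv}) with tangential $\xi$, $\theta$ depends only on $t$ there, and then $H$ is the classical curvature where $\theta>0$. Since the smooth flow satisfies (\ref{brakke}) with equality, (\ref{brakke}) for $\mu_t$ says that $\theta$ is non-increasing in $t$. Then so is $(\theta-1)_+$. Hence $\omega_t:=(\theta-1)_+\HH^{d-1}\llcorner\mathcal M_t\le\mu_t$ satisfies
\begin{align}\label{excess}
\iint\Big(\partial_t\zeta+\frac12H\cdot\nabla\zeta-\frac12\zeta|H|^2\Big)d\omega_tdt\ge0
\end{align}
for all smooth $\zeta\ge0$ with compact support in $((0,T)\times\T)\setminus\mathcal S$.

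Cover $\mathcal S\cap\{t\le T\}$ by finitely many parabolic cylinders $Q_j$ of radii $r_j$ with $\sum_jr_j^{d-1}\le\delta$. Mollifying the minimum of standard cut-off functions, we obtain a smooth $\phi$ with values in $[0,1]$ that vanishes near this set, equals $1$ outside $\bigcup_j3Q_j$, and satisfies $|\partial_t\phi|+|\nabla\phi|^2\le C\sum_jr_j^{-2}1_{3Q_j}$.

Insert $\zeta=\beta(t)\phi^2$ into (\ref{excess}), where $0\le\beta\in C_0^\infty((0,T))$. By Young's inequality and $\mu(3Q_j)\le Cr_j^{d+1}$, we get $\iint\beta'\phi^2d\omega_tdt\ge-C\delta\sup\beta$. Letting $\delta\downarrow0$, we see that $\omega_t(\T)$ is essentially non-increasing. It vanishes for small $t$, so $\theta\le1$ for a.~e.\ $t<T$.

\proofof{Lemma \ref{Le1}}

\step{1} Elementary bounds. Inequality (\ref{tri}) is the triangle inequality along the four values
\[
w^n(x),\quad w^{n-1}(x-\sqrt ha),\quad w^n(\tilde x),\quad w^{n-1}(\tilde x-\sqrt hc).
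\]
For $|z|\le1$, average it over $a,b\in B_1$ with $c=z-a-b$. Since the density of $\gamma$ is bounded below on $B_3$, this gives (\ref{growth}). For general $z$, split $z$ into an odd number, at most $|z|+2$, of equal pieces of length at most one, and iterate (\ref{tri}).

On a.~e.\ segment, the distance $\sigma$ between the values of $w^0$ at the end points is at most the sum of the jumps in between. By slicing, with $\nu$ the normal of the initial interfaces,
\[
\int\zeta\,m^0(x,z)dx\le\int\big(\sup_{B_{\sqrt h|z|}(x)}\zeta\big)\,|z\cdot\nu|\,|\nabla w^0|_\sigma.
\]
With (\ref{moments}), this gives $\int\rho^0dx\le E_0$ and the bound on $\limsup\int\zeta\rho^0dx$.

\step{2} Two consequences of minimality. By (\ref{scheme}),
\begin{align}\label{min}
\rho^n=\frac1{2c_0\sqrt h}\min_i\psi_i^n\qquad\text{for }n\ge1.
\end{align}
In particular $\rho^1\le\rho^0$. Moreover, $\rho^n$ is Lipschitz, and $\nabla\min_j\psi_j^n=\nabla\psi_i^n$ a.~e.\ on $\{w^n=i\}$. Differentiating the kernel, we obtain $\sqrt h\,\nabla\rho^n=-\int z\,m^n\gamma(dz)$. Hence for every smooth vector field $\eta$,
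\begin{align}\label{stat}
\iint\sqrt h\,z\cdot\eta\;m^n\,dx\,\gamma(dz)=\iint h\,\nabla\cdot\eta\;m^n\,dx\,\gamma(dz).
\end{align}

Next suppose $h\sup|\nabla\xi|<1$, so that $y\mapsto y+h\xi(y)$ is a diffeomorphism of $\T$. We bound $\rho^{n+1}$ at the point $y+h\xi(y)$ by choosing $i=w^{n-1}(y)$ in (\ref{min}). Changing variables, $2c_0\sqrt h\int\zeta\rho^{n+1}dx$ is at most
\[
\int_{\T}\!\int_{\R^d}\zeta(y+h\xi(y))\det(I+h\nabla\xi(y))\,G_h(x-y-h\xi(y))\,\sigma(w^{n-1}(y),w^n(x))\,dxdy.
\]
Writing $y=x-\sqrt hz$ and using periodicity, this becomes
\begin{align}\label{comp}
\int\zeta\rho^{n+1}dx\le\iint K\,m^n\,dx\,\gamma(dz),
\end{align}
where, with $\xi$ and $\nabla\xi$ evaluated at $y$,
\[
K:=\zeta(y+h\xi)\det(I+h\nabla\xi)\exp\big(\sqrt h\,z\cdot\xi-\tfrac h2|\xi|^2\big).
\]
The choice $\zeta=1$, $\xi=0$ shows $\int\rho^{n+1}dx\le\int\rho^ndx$ and completes i).

\step{3} Proof of ii). By (\ref{growth}), $\iint e^{|z|}m^ndx\,\gamma(dz)\le CE_0$. So in $K$ we may neglect terms of size $h^{3/2}e^{|z|}$. Up to such terms,
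\[
K=\zeta(y)+\sqrt h\,z\cdot(\zeta\xi)(y)+h\Big(\nabla\cdot(\zeta\xi)+\frac\zeta2\big((z\cdot\xi)^2-|\xi|^2\big)\Big)(x).
\]
Expanding the first two terms around $x$ gives
\begin{multline*}
K=\zeta+\sqrt h\,z\cdot(\zeta\xi-\nabla\zeta)+h\Big(\nabla\cdot(\zeta\xi)-z\otimes z:\nabla\big(\zeta\xi-\tfrac12\nabla\zeta\big)\\
+\frac\zeta2\big((z\cdot\xi)^2-|\xi|^2\big)\Big),
\end{multline*}
with everything evaluated at $x$. By (\ref{stat}), the term of order $\sqrt h$ may be replaced in (\ref{comp}) by $h\nabla\cdot(\zeta\xi-\nabla\zeta)$. This is (\ref{dual}).

\step{4} Proof of iii). Let $X$ be smooth with $|X|\le1$, and put $\xi:=G_h*X$. Then $|\xi|\le1$ and $|\nabla\xi|\le C/\sqrt h$. So for $\zeta=1$,
\[
K=1+h\nabla\cdot\xi(y)+\sqrt h\,z\cdot\xi(y)+O(he^{|z|}),
\]
uniformly in $X$. On the other hand, by definition (\ref{stress}),
\[
\int S^n:\nabla X\,dx=\iint\Big(\nabla\cdot\xi(x)+\nabla\cdot\xi(y)-z\cdot\frac{\xi(x)-\xi(y)}{\sqrt h}\Big)m^ndx\,\gamma(dz).
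\]
The terms evaluated at $x$ cancel by (\ref{stat}). By (\ref{comp}), the remaining ones are at least $-\Delta^n-CE_0$. Taking the infimum over $X$ gives (\ref{divS}).

\proofof{Lemma \ref{Le2}}

We regard all functions as periodic on $\R^d$ and rescale to $h=1$. Let $\Phi$ be the standard normal distribution function. Let $Z$ and $W$ be standard Gaussians in $\R^d$ and $\R$.

\step{1} Definition of $\Sigma^n$. Put $a_i^n:=G_1*\chi_i^{n-1}$. For $k\ne i$ the triangle inequality gives
\[
\psi_k^n-\psi_i^n=\sum_j\big(\sigma(k,j)-\sigma(i,j)\big)a_j^n\ge\sigma(k,i)\big(a_i^n-(1-a_i^n)\big).
\]
Hence $a_i^n>\frac12$ implies $w^n=i$.

The function $r_i^n:=\Phi^{-1}(a_i^n)$ is $1$-Lipschitz or identically $\pm\infty$, cf.~\cite{BL}. Indeed, among sets $A$ of given Gaussian measure, a half space maximizes $\int_Az\cdot e\,G_1dz$, which means $|\nabla a_i^n|\le\Phi'(r_i^n)$. We set
\[
\delta^n:=\max\{0,r_1^n,\dots,r_P^n\},\qquad\Sigma^n:=\{\delta^n\le R\}.
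\]
If $x\notin\Sigma^n$, then some $r_i^n$ is positive on $B_R(x)$. So $w^n=i$ on this ball, and $a_i^{n+1}(x)>\frac12$ by the choice of $R$. This proves i).

\step{2} Comparison with a reflected walk. We claim that for $k\ge1$ and $b\ge0$
\begin{align}\label{dom}
\PP\big(\delta^k(x+Z)>b\big)\le\PP\big(|\delta^{k+1}(x)+W|>b\big).
\end{align}
The set $\{\delta^k>b\}$ is the union of the sets $U_i:=\{r_i^k>b\}$. By Step 1, the $b$-neighborhood of $U_i$ is contained in $\{w^k=i\}$.

The Gaussian isoperimetric inequality \cite{Bo} states that passing from a set to its $b$-neighborhood increases $\Phi^{-1}$ of its Gaussian measure by at least $b$. Hence
\[
\PP(x+Z\in U_i)\le g\big(a_i^{k+1}(x)\big),\qquad g(a):=\Phi(\Phi^{-1}(a)-b).
\]
We have $g(0)=0$, and $g$ is convex since $g'(a)=\exp(b\Phi^{-1}(a)-\frac{b^2}2)$ is non-decreasing.

The numbers $a_i^{k+1}(x)$ sum to one, and none exceeds $\bar a:=\Phi(\delta^{k+1}(x))\ge\frac12$. So they are majorized by $(\bar a,1-\bar a,0,\dots,0)$, and by convexity
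\[
\sum_ig\big(a_i^{k+1}(x)\big)\le g(\bar a)+g(1-\bar a)=\Phi(\delta^{k+1}(x)-b)+\Phi(-\delta^{k+1}(x)-b).
\]
This is (\ref{dom}).

\step{3} Iteration. For continuous non-increasing $f\colon[0,\infty]\to[0,1]$, the function $Qf(r):=\EE f(|r+W|)$ is of the same type, and (\ref{dom}) gives $G_1*f(\delta^k)\ge(Qf)(\delta^{k+1})$. Since $\psi_i^k\ge\underline\sigma(1-a_i^k)$, (\ref{min}) implies $\rho^k\ge c\,\Phi(-\delta^k)$. Therefore
\[
G_j*\rho^{n-j}(x)\ge c\,\EE\,\Phi\big(-|\delta^n(x)+\sqrt jW|\big).
\]
For $\delta^n(x)\le R$, the expectation is at least $\Phi(-R-1)\,\PP(\sqrt j|W|\le1)\ge c/\sqrt{j+1}$. This proves ii).

\proofof{Lemma \ref{Le3}}

We may assume $\nu=e_1$ and write $z=(z_1,z')$.

\step{1} Reduction to one variable. The even part $\bar D$ of $D$ satisfies $\bar D(a+b+c)\le\bar D(a)+\bar D(b)+\bar D(c)$ almost everywhere. Define the even function $f(r):=\EE\bar D(r,Z')$, with $Z'$ standard Gaussian in $\R^{d-1}$. The integral in the lemma is a positive multiple of
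\[
J:=\int_0^\infty k(r)f(r)dr,\qquad k(r):=(2-r^2)e^{-r^2/2}.
\]
Let $f_\eps$ be the convolution of $f$ with the Gaussian of variance $\eps^2$. Let $U_0,\dots,U_3$ be independent centered Gaussian vectors with covariance $\frac12{\rm diag}(\eps^2,1,\dots,1)$. All differences $U_l-U_{l'}$, $l\ne l'$, have the same law, and $(U_1-U_0,U_2-U_1,U_3-U_2)$ has a density. Inserting $r_le_1+U_l-U_{l-1}$, $l=1,2,3$, into the inequality for $\bar D$, we obtain for \emph{all} real $r_1,r_2,r_3$
\begin{align}\label{sub1}
f_\eps(r_1+r_2+r_3)\le f_\eps(r_1)+f_\eps(r_2)+f_\eps(r_3).
\end{align}

\step{2} We claim that for every $b>0$
\begin{align}\label{avg}
\frac{f(r)}r\le A(b):=\frac2{b^2}\int_0^bf\qquad\text{for a.~e.\ }r\ge\tfrac32b.
\end{align}
It is enough to prove this for $f_\eps$. Subtract a linear function from $f_\eps$ so that the result $g$ has $\int_0^bg=0$. Then $g$ still satisfies (\ref{sub1}), and we have to show $g(r)\le0$.

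Averaging $g(y+b)\le g(y)+g(u)+g(b-u)$ over $u\in(0,b)$ gives $g(y+b)\le g(y)$. So $\int_y^{y+b}g$ is non-increasing in $y$, and thus non-positive for $y\ge0$. Now integrate
\[
g(r)\le g(u)+g(u+\tfrac b2)+g(r-\tfrac b2-2u)
\]
over $u\in(0,\frac b2)$. This gives $\frac b2g(r)\le\frac12\int_{r-3b/2}^{r-b/2}g\le0$.

\step{3} The inequality. Let $\mathsf B\in(0,\sqrt2)$ and $\mathsf R\in(\sqrt2,\infty)$ be random variables with
\[
\PP(\mathsf B\le b)=\frac e4b^4e^{-b^2/2},\qquad\PP(\mathsf R>r)=\frac e2r^2e^{-r^2/2}.
\]
Their densities are $-\frac e4b^2k'(b)$ and $-\frac e2rk(r)$. We integrate by parts on $(0,\sqrt2)$, using $k(\sqrt2)=0$. With the non-increasing function $\alpha(s):=\mathop{\rm ess\,sup}_{r>s}f(r)/r$, we obtain from (\ref{avg})
\begin{align}\label{J}
\frac e2J=\EE A(\mathsf B)-\EE\frac{f(\mathsf R)}{\mathsf R}\ge\EE\alpha(\tfrac32\mathsf B)-\EE\alpha(\mathsf R).
\end{align}

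Next we check that
\[
\PP(\tfrac32\mathsf B\le s)+\PP(\mathsf R>s)>1\qquad\text{for all }s>0.
\]
For $s^2\le2$ and for $s^2\ge\frac92$, one term equals $1$ and the other is positive. The first term is increasing, and exceeds $0.34$ at $s^2=2$ and $0.62$ at $s^2=3$. The second is decreasing, and exceeds $0.90$ at $s^2=3$ and $0.64$ at $s^2=\frac92$. This covers the two remaining intervals.

By the layer cake formula, the right side of (\ref{J}) is non-negative, and it is positive unless $\alpha$ is constant.

\step{4} The case of equality. If $J=0$, then $\alpha$ is a constant $\kappa$. By (\ref{J}), $A=\kappa$ on $(0,\sqrt2)$ and $f(r)=\kappa r$ for a.~e.\ $r>\sqrt2$. Hence $f(r)=\kappa|r|$ almost everywhere.

By (\ref{sub}), $D(z)\le D(\tilde z)+D(-b)+D(z-\tilde z-b)$ for a.~e.\ $(z,\tilde z,b)$. We average over $|b_1|<\delta:=|z_1-\tilde z_1|$ and $|b'|<1$. Let $z,\tilde z$ range over a bounded set, on which the constants may depend. Since $D\le2\bar D$, the averages of the last two terms are at most $\frac C\delta\int_{-2\delta}^{2\delta}f\le C\kappa\delta$.

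So $D$ agrees a.~e.\ with a continuous function of $z_1$, whose even part is $\kappa|z_1|$. For this representative, (\ref{sub}) holds everywhere and $D(0)=0$. The choice $a=c=0$ shows that it is even.

\proofof{Proposition \ref{Pr1}}

We drop the index $n$ from $m^n$ and $S^n$.

\step{1} The limiting profile. By (\ref{growth}), along a subsequence
\[
m\,dxdz\rightharpoonup D_x(z)\,\mu(dx)dz,\qquad0\le D_x(z)\le C(1+|z|).
\]
Also by (\ref{growth}), we may test with $G_1$ times functions of polynomial growth. In particular $\int D_x\,d\gamma=1$. Testing (\ref{tri}) with non-negative continuous functions of $(x,a,b,c)$ of compact support, we see that $D_x$ satisfies (\ref{sub}) for $\mu$-a.~e.\ $x$.

The shifts and the convolution in (\ref{stress}) disappear in the limit, so
\[
S\,dx\rightharpoonup A\mu,\qquad A(x):=\int(2I-z\otimes z)D_x(z)\gamma(dz).
\]
By (\ref{divS}), $\nabla\cdot(A\mu)$ is a finite measure.

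\step{2} The matrix $A$ is singular $\mu$-almost everywhere. We use a blow-up argument in the spirit of \cite{AS}. Since $\mu$ is concentrated on a set of finite $\HH^{d-1}$-measure, for $\mu$-a.~e.\ $x$
\begin{align}\label{dens}
\limsup_{r\downarrow0}r^{1-d}\mu(B_r(x))>0,
\end{align}
cf.~\cite[Theorem 2.56]{AFP}. Moreover, $\mu$-a.~e.\ $x$ is a Lebesgue point of $A$ with $|\nabla\cdot(A\mu)|(B_r(x))=O(\mu(B_r(x)))$.

Fix such an $x$. There are radii $r\downarrow0$ with $\mu(B_{r/2}(x))\ge2^{\frac12-d}\mu(B_r(x))$, since otherwise $\mu(B_r(x))=O(r^{d-\frac12})$, contrary to (\ref{dens}). Rescale $\mu\llcorner B_r(x)$ to a probability measure on $B_1$. Any weak limit $\tau$ on the open ball satisfies
\[
\tau(B_1)\le1,\qquad\tau(\overline B_{1/2})\ge2^{\frac12-d},\qquad A(x)\nabla\tau=0.
\]
If $A(x)$ were invertible, $\tau$ would have constant density, so that $\tau(\overline B_{1/2})\le2^{-d}$. This is a contradiction.

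\step{3} Rectifiability. Let $\nu(x)$ be a unit vector in the kernel of $A(x)$. Lemma \ref{Le3} and (\ref{moments}) give $D_x(z)=|z\cdot\nu(x)|$ and $A=I-\nu\otimes\nu$. So the varifold with mass $\mu$ and planes $\nu^\perp$ has bounded first variation.

Allard's theorem \cite[5.5(1)]{Al72} states that such a varifold is rectifiable if (\ref{dens}) holds almost everywhere. In particular, $\pm\nu$ is determined by $\mu$, and (\ref{flat}) holds along the whole sequence.

\step{4} Passage to a single iterate. Set
\[
p(x,z):=\frac1{\sqrt h}\sigma\big(w^n(x),w^n(x-\sqrt hz)\big).
\]
The triangle inequality gives
\begin{align}
|p(x,z)-m(x,z)|&\le m(x-\sqrt hz,0),\label{pm}\\
|p(x,z+y)-p(x,z)|&\le p(x-\sqrt hz,y).\label{pp}
\end{align}
Average (\ref{tri}) over $a,b\in B_\delta$ with $c=-a-b$. By (\ref{flat}), this yields $\limsup\int m(x,0)dx\le CE_0\delta$ for every $\delta>0$. So (\ref{pm}) gives
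\begin{align}\label{pm2}
\sup_z\int|p(x,z)-m(x,z)|dx\to0.
\end{align}
In particular, $E_h(w^n)=c_0\iint p\,dx\,\gamma(dz)\to c_0\mu(\T)$. Averaging (\ref{pp}) over $y\in B_\delta$ and letting $\delta\downarrow0$ after $h\downarrow0$, we upgrade (\ref{flat}) to
\begin{align}\label{fixedz}
p(\cdot,z)dx\rightharpoonup|z\cdot\nu|\,\mu\qquad\text{for every }z.
\end{align}

The difference quotient of $\sigma(i,w^n)$ in direction $z$ is bounded in modulus by $p(\cdot,z)$. Hence $|z\cdot\nabla\sigma(i,w)|\le|z\cdot\nu|\mu$ for all $z$ and $i$. This implies $|\nabla w|_\sigma\le\mu$, and that the interfaces of $w$ have normal $\pm\nu$.

\proofof{Proposition \ref{Pr2}}

We show that the energy on a normal line is close to the length of a chain of phases, and that it is nearly the same on most lines. The second point follows Allard \cite{Al86}.

\step{1} Blow-up. By (\ref{divS}), we may assume $|\nabla\cdot S|dx\rightharpoonup\lambda$. At $\mu$-a.~e.\ point $x_0$ the following hold:
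\begin{itemize}
\item $\mu$ has the tangent plane $\nu(x_0)^\perp$ with multiplicity $\theta:=\theta(x_0)$;
\item $x_0$ is a Lebesgue point of $\nu\otimes\nu$;
\item $\lambda(B_r(x_0))=O(r^{d-1})$;
\item the blow-ups of $w$ converge to $w^\pm$ on the two sides of the plane.
\end{itemize}
Choose coordinates $x=(x',x_d)$ with $x_0=0$ and $\nu(x_0)=e_d$. Replace $w^n(x)$, $p(x,z)$, $S(x)$ by $w^n(rx)$, $rp(rx,z)$, $rS(rx)$, keeping the names. The role of $\sqrt h$ is now played by $\eps:=\sqrt h/r$.

All limits below are iterated: first $h\downarrow0$, then $r\downarrow0$. We write $f\approx g$ if $\lim_{r\downarrow0}\limsup_{h\downarrow0}\int_K|f-g|=0$ for all compact sets $K$. Thus $\nabla\cdot S\approx0$. By (\ref{fixedz}), for all fixed $a$ and $z$,
\begin{align}\label{base}
p(\cdot+\eps a,z)dx\rightharpoonup\theta|z_d|\,\HH^{d-1}\llcorner\{x_d=0\}.
\end{align}
Relations $\approx$ involving these functions may be integrated over $a$ and $z$ against Gaussian weights. This follows by applying Fatou's lemma twice. For fixed $r$, the local $L^1$ norms of $p(\cdot+\eps a,z)$ are at most $C_r(1+|z|)$, by (\ref{growth}) and (\ref{pm}). Their upper limits in $h$ are $O(|z|)$, uniformly for small $r$.

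\step{2} Energy per line. Fix $\eta\in C_0^\infty((-1,1))$ with $0\le\eta\le1$ and $\eta=1$ on $[-\frac12,\frac12]$. Put
\[
[f](x'):=\int\eta(x_d)f(x',x_d)dx_d,\qquad q_s:=[p(\cdot,se_d)],\qquad\Theta:=q_1.
\]
We claim that for all $a$ and $z$
\begin{align}\label{line}
[p(\cdot+\eps a,z)]\approx|z_d|\,\Theta.
\end{align}
If $a_d=0$, the triangle inequality gives
\[
|p(x+\eps a,z)-p(x,z)|\le p(x+\eps a,a)+p(x+\eps(a-z),a),
\]
and the right side is $\approx0$ by (\ref{base}). Likewise, by (\ref{pp}), the tangential part of $z$ is irrelevant. Normal shifts by $O(\eps)$ are negligible because $\eta$ is Lipschitz. Finally, $p(x,-z)=p(x+\eps z,z)$. So the left side of (\ref{line}) is $\approx q_{|z_d|}$.

For $s,s'\ge0$ the function
\[
p(x,se_d)+p(x-\eps se_d,s'e_d)-p(x,(s+s')e_d)
\]
is non-negative and tends to zero weakly by (\ref{base}). So it is $\approx0$, and $q_{s+s'}\approx q_s+q_{s'}$. This gives $q_s\approx s\Theta$ for rational $s$. The relation extends to all $s>0$, since the local $L^1$ norm of $q_{s'}$ is asymptotically $O(s')$. This proves (\ref{line}).

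\step{3} We claim $\Theta\approx\theta$. By (\ref{stress}), (\ref{pm2}), (\ref{line}) and (\ref{moments}),
\[
[S]\approx\Theta\,(I-e_d\otimes e_d).
\]
Moreover, for $k<d$,
\[
\sum_{l<d}\partial_l[S_{kl}]=[(\nabla\cdot S)_k]+\int\eta'S_{kd}\,dx_d\approx0,
\]
where we used (\ref{base}) and that $\eta'$ vanishes near $0$. Hence on $\R^{d-1}$
\[
\nabla\Theta=\nabla\cdot X+f,\qquad X\approx0,\quad f\approx0,\quad0\le\Theta\rightharpoonup\theta.
\]
The claim is now the strong constancy lemma of \cite{Al86}, whose proof we recall. We may argue along a diagonal sequence. For a cut-off function $\varphi\ge0$ we have $\nabla(\varphi\Theta)=\nabla\cdot(\varphi X)+g$, where $g$ has fixed compact support and is bounded in $L^1$. Therefore
\[
\varphi\Theta=\triangle^{-1}\nabla\cdot\nabla\cdot(\varphi X)+\triangle^{-1}\nabla\cdot g.
\]
The first term tends to zero as a distribution. It also tends to zero in measure, by the Calder\'on--Zygmund weak-type estimate. The second term is precompact in $L^1_{loc}$, and hence converges there to $\varphi\theta$. So $\varphi\Theta\to\varphi\theta$ in measure. As these functions are non-negative and their integrals converge, they converge in $L^1$.

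\step{4} Chains of phases. Let $Q:=\{|x'|<1,\ -2<x_d<-1\}$ and $L:=\lceil3/\eps\rceil$. Define
\[
N(x):=\eps\sum_{k=1}^Lp(x+k\eps e_d,e_d).
\]
This is the $\sigma$-length of the chain of phases $w^n(x+k\eps e_d)$, $k=0,\dots,L$.

For $s\in(0,1)$, let $N_s(x)$ be the length of the finer chain with $k=0,s,1,1+s,\dots,L,L+s$. By the triangle inequality, $N_s$ dominates both $N$ and $N(\cdot+s\eps e_d)$.

The weight $\eps\sum_{k=1}^L1_{(-2,-1)}(x_d-k\eps)$ is bounded, is supported in $[-3,3]$, and tends to $1$ uniformly near $x_d=0$. So by (\ref{base}), the integrals of all three functions over $Q$ tend to $\theta|Q|$. Consequently
\[
\int_Q|N(x)-N(x+s\eps e_d)|dx\to0.
\]
We now average over $s$ and note that
\[
\int_0^1N(x+s\eps e_d)ds=\int_{x_d+\eps}^{x_d+(L+1)\eps}p\big((x',y),e_d\big)dy.
\]
For $x\in Q$, the right side differs from $\Theta(x')$ by at most the integral over $\frac12\le|y|\le3$, which is $\approx0$ by (\ref{base}). With Step 3 we conclude that $N\to\theta$ in $L^1(Q)$.

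Outside a subset of $Q$ of vanishing measure, the chain starts at $w^-$ and ends at $w^+$. So $\theta$ is a limit of lengths of chains from $w^-$ to $w^+$. Any bounded interval contains only finitely many such lengths, and hence $\theta$ is one of them.

\end{document}
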